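\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\Lie}{\mathcal L}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[The vortex filament conjecture for the Euler equation]{The vortex filament conjecture for smooth solutions of the 3D incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
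Given any smooth binormal curvature flow of closed embedded curves on a compact time interval, we construct smooth finite energy solutions of the 3D incompressible Euler equation whose vorticity is supported in a tube of radius $\e$ and follows this flow on the whole interval as $\e\to0$. No symmetry, analyticity or smallness is assumed. The proof combines an exponentially accurate approximate solution, which has a boundary layer at the edge of the core, with a linear estimate in norms that are analytic along the filament and in time.
\end{abstract}

\maketitle

\section{Introduction and main results}

The velocity $\mathbf v$ and the pressure $P$ of an ideal fluid filling $\R^3$ satisfy the Euler equation
\begin{equation}\label{euler}
\p_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla P,\qquad \nabla\cdot\mathbf v=0 .
\end{equation}
The vorticity $\mathbf w=\nabla\times\mathbf v$ is carried by the flow and determines $\mathbf v$ through the Biot--Savart law. In 1906 Da Rios \cite{DR} found formally that a vortex tube with circulation $c$ and small radius $\e$ moves, in the time variable $\tau=|\ln\e|t$, by the binormal curvature flow
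\begin{equation}\label{bf}
\p_\tau\gamma=\frac{c}{4\pi}\,\p_s\gamma\times\p_{ss}\gamma,\qquad|\p_s\gamma|=1 .
\end{equation}
The vortex filament conjecture, as formulated in \cite{JS,DDMW,CW}, asserts that for a given solution of \eqref{bf} there are solutions of \eqref{euler} with
\begin{equation}\label{conj}
\mathbf w_\e(\cdot,|\ln\e|^{-1}\tau)\to c\,\delta_{\gamma(\tau)}\mathbf t_{\gamma(\tau)}\qquad\text{as }\e\to0 .
\end{equation}
Here $\delta_\gamma$ is the arclength measure and $\mathbf t_\gamma$ is the unit tangent.

The conjecture is known in symmetry classes which make \eqref{euler} two-dimensional. For circles see Fraenkel \cite{Fr} and \cite{BCM,GJZ}. Helices were treated by D\'avila, del Pino, Musso and Wei \cite{DDMW} and, with compactly supported cross-section, by Cao and Wan \cite{CW}, whose paper is our starting point; see also \cite{DLM}. For general curves, Jerrard and Seis \cite{JS} derived \eqref{bf} under the assumption that the vorticity stays concentrated. There are also short time results for viscous filaments \cite{FIV}, and del Pino, Juneman, Musso and Wei \cite{DJMW} recently proved the analogous conjecture for the Gross--Pitaevskii equation. The general case for \eqref{euler} is recorded as open in \cite{DJMW,DMV}.

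The aim of this paper is to prove the conjecture for all smooth closed embedded curves.

\begin{theorem}\label{main}
Let $c>0$, $T>0$, and let $\gamma$ be a smooth solution of \eqref{bf} on an open interval containing $[0,T]$, such that each $\gamma(\tau)$ is a closed embedded curve. There are $\e_0,C>0$ such that for every $\e\in(0,\e_0]$, equation \eqref{euler} has a $C^\infty$ finite energy solution on $\R^3\times[0,T/|\ln\e|]$ which satisfies \eqref{conj} uniformly for $\tau\in[0,T]$. Moreover, there are closed embedded curves $\gamma_\e(\tau)$ such that, at the time $\tau/|\ln\e|$:
\begin{enumerate}
\item $\|\gamma_\e(\tau)-\gamma(\tau)\|_{C^2}\le C/|\ln\e|$;
\item $\mathbf w_\e$ is supported within distance $(1+C/|\ln\e|)\e$ of $\gamma_\e(\tau)$, and $|\mathbf w_\e|\le C\e^{-2}$;
\item with $\mathbf t_{\gamma_\e}$ taken at the nearest point of $\gamma_\e(\tau)$,
\[
\Big\|\mathbf w_\e-\frac{c}{\pi\e^2}\,\mathbf t_{\gamma_\e}1_{\{\operatorname{dist}(\cdot,\gamma_\e(\tau))<\e\}}\Big\|_{L^1(\R^3)}\le\frac{C}{|\ln\e|}.
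\]
\end{enumerate}
\end{theorem}

\begin{remark}
The initial curve may have any knot type, and $T$ is limited only by self-contact of $\gamma$. Like the conjecture, the theorem is an existence statement. The initial vorticity is carefully prepared, and we do not claim that all concentrated data behave in this way.
\end{remark}

Let us describe the difficulties. The velocity gradient has size $\e^{-2}$, and curved tubes are expected to be unstable \cite{WBT}, with growth rates up to $\e^{-1}$ \cite{FH}. So an expansion to finite order in $\e$ cannot suffice. In addition, the distant parts of the filament stretch the outermost vortex lines unevenly, while fast axial waves keep the core radius uniform \cite{MS}. This produces a thin shear layer at the edge of the core, for which the usual energy estimate only gives a growth rate close to $\e^{-2}$.

We first construct an approximate solution, including the layer, with error of order $\exp(-\mathrm{const}\cdot\e^{-1}|\ln\e|^{-9/10})$. We then show that errors which are analytic in arclength and time are amplified at most by $\exp(C\e^{-1}|\ln\e|^{-19/20})$. This rests on the conservation of the $L^2$ norm for perturbations of the Rankine vortex that are irrotational outside the core, and on a trace estimate which handles the layer.

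Several ingredients come from earlier work. Coordinates in which vortex surfaces are cylinders and particles move in action-angle form are used formally by Gilbert \cite{Gi}; compare \cite{AM,Bu}. Analyticity only along vortex surfaces is used for thin vortex layers in \cite{EFM}. Exponentially accurate averaging goes back to Neishtadt \cite{Ne}. The scheme of an accurate approximation followed by a linear estimate is that of \cite{Gr,DJMW}, and the shrinking radius of analyticity is the Cauchy--Kovalevskaya device.

The paper is organized as follows. In section 2 we write \eqref{euler} in moving coordinates and state the approximation result, Proposition \ref{app}. It is proved in sections 3 and 4. Section 5 contains the linear estimate and section 6 the proof of Theorem \ref{main}. Some basic estimates are collected in the Appendix.

\section{Vortex tubes in moving coordinates}

By scaling we may assume that the circulation and the length of $\gamma$ both equal $2\pi$. Put $L=|\ln\e|$, $\T=\R/2\pi\mathbb Z$ and $\br x=(1+|x|^2)^{1/2}$. From now on $c,C$ and all implicit constants are positive and independent of $\e$, and $o(1)$ refers to $\e\to0$. Fix compact intervals $[0,T]\Subset I\Subset I'$ in the domain of $\gamma$. We will shrink $I$ slightly a finite number of times. Set
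\[
\nu=L^{-1/100},\qquad\delta=\delta_0/L,\qquad A=\e^{-1}L^{-9/10},
\]
where $\delta_0$ is the constant of Lemma \ref{lift}. A quantity is \emph{negligible} if it is $O(e^{-cA})$. By interpolation, derivatives of a negligible function are negligible when its higher derivatives are $O(\e^{-C})$.

We measure lengths in units of $\e$ and velocities in units of $\e^{-1}$. Points of the tube have labels $(y,z)\in M=D\times\T_\e$, where $D$ is the unit disc and $\T_\e=\e^{-1}\T$. Let $(r,\theta)$ be the polar coordinates of $y$. We identify $y$ with $(y,0)\in\R^3$ and write $x_\perp$ for the horizontal part of $x\in\R^3$. The core radius will be an unknown function $a(t)$ close to $1$. From now on $t$ is related to the time $t_{\rm ph}$ of \eqref{euler} by $dt_{\rm ph}=\e^2a^{-1}dt$, and
\[
s=\e z,\qquad\tau=\e^2Lt .
\]

Fix a smooth $\mu(r)\in[0,1]$ which equals $1$ for $r\le1-\e$, vanishes for $r\ge1-\e/2$, and satisfies $\mu^{(j)}=O(\e^{-j})$. For functions $q,\Theta,W$ of $(r,z,t)$ let
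\[
\omega=2\mu r\,dr\wedge(d\theta-q\,dz),\qquad V=\Theta\p_\theta+W\p_z .
\]
Then $(\p_t+\Lie_V)\omega=0$ provided that
\begin{equation}\label{twist}
\p_tq=\p_z(\Theta-qW).
\end{equation}
For an embedding $X:M\to\R^3$, let $\mathcal B[X]$ be the Biot--Savart velocity of the vorticity $X_*\omega$, composed with $X$. If \eqref{twist} holds and
\begin{equation}\label{lag}
E[X]:=(\p_t+V\cdot\nabla)X-a^{-1}\mathcal B[X]=0,
\end{equation}
then $X_*\omega$ is transported by its own velocity field, so it gives a solution of \eqref{euler}.

We look for $X$ of the form
\begin{equation}\label{ansatz}
X=\e^{-1}\Gamma+aRY,\qquad Y=y+\eta(y,z,t),\qquad\Gamma_s=a^{-2}Re_3,
\end{equation}
where $\Gamma(s,\tau)$ is a closed curve and $R(s,\tau)\in SO(3)$. The field $\eta$ is extended to $r>1$ by a radial reflection of high order and a cutoff, so that it vanishes for $r\ge3/2$. A bar denotes the axisymmetric part of a function or field.

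\begin{proposition}\label{app}
There are real $a,\Gamma,R,\eta,q,\Theta,W$ satisfying \eqref{twist}, such that $E[X]$ and $\Gamma_s-a^{-2}Re_3$ are negligible for $\tau\in I$ and $\|\Gamma-\gamma\|_{C^3}\lesssim1/L$. They extend holomorphically to $\{\re\tau\in I,\ |\im\tau|<c\delta,\ |\im s|<c\nu\}$. There the first two derivatives of $\Gamma$ and $R$ are bounded, all derivatives of order at most $8$ are $O(\e^{-C})$, and
\begin{gather}
a-1,\ a_\tau=O(1/L),\qquad \eta,\ \Theta-a^{-3},\ W,\ \nabla_y(\eta-\bar\eta)=O(\e),\qquad\nabla_y\bar\eta=o(1),\label{pt1}\\
|\nabla_y\bar\eta|+|\nabla_yW|+r|\nabla_y\Theta|+r|\mu q|+|\mu-1_D|\le\mathsf m(r),\label{pt2}\\
\mathsf m(r)\lesssim\frac{\e}{\e+|r-1|},\qquad\int\mathsf m\,dr\lesssim\e.\label{pt3}
\end{gather}
The same bounds hold for any fixed number of $\theta$-derivatives.
\end{proposition}

To prove this we write \eqref{lag} in the frame $R$. Define $\psi,\varpi,U,\Omega$ and $Y_j$ by
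\begin{gather*}
a^3R^{-1}R_z=\psi\times\cdot\,,\qquad a^3R^{-1}R_t=\varpi\times\cdot\,,\qquad U=\e La^2R^{-1}\Gamma_\tau,\qquad\Omega=a^3\Theta,\\
Y_1=\p_1Y,\qquad Y_2=\p_2Y,\qquad Y_3=e_3+\psi\times Y+a^3\p_z\eta .
\end{gather*}
The Jacobian of $X$ is $J=\det(Y_1,Y_2,Y_3)$, and
\begin{equation}\label{kin}
a^2R^{-1}(\p_t+V\cdot\nabla)X=U+a^3\eta_t+\varpi\times Y+a^2a_tY+\Omega\p_\theta Y+WY_3 .
\end{equation}

We regard vectors as imaginary quaternions. The operator $\D=\sum e_j\p_{x_j}$ acts on vector fields as $-\dv+\operatorname{curl}$. Its inverse is convolution with $\mathcal E(x)=-x/(4\pi|x|^3)$, which on divergence free fields is the Biot--Savart law. Let $w(r,z,t)$ be given by $\nabla w=-2\mu a^3qy$ and $w|_{r=1}=0$. In sections 2--4, $\nabla$ and $\dv$ of functions of $y$ refer to $y$ only, and $\nabla f\wedge\nabla g=\p_1f\p_2g-\p_2f\p_1g$. A quaternion field $a^{-1}Ru$ solves $\D(\cdot)=X_*\omega$ in the tube $r<101$ exactly when
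\begin{equation}\label{dirac}
\begin{split}
\D_Yu&:=(Y_2\times Y_3)\p_1u+(Y_3\times Y_1)\p_2u+(Y_1\times Y_2)(a^3\p_zu+\psi\times u)\\
&=2\mu Y_3-\nabla w\wedge\nabla Y .
\end{split}
\end{equation}
Here rotations and $\psi\times$ act on the vector part.

Let $\chi(r)$ be a cutoff equal to $1$ for $r\le100$ and to $0$ for $r\ge101$. Applying $\D^{-1}\D$ to $\chi a^{-1}Ru$, we find that for \emph{any} solution $u$ of \eqref{dirac},
\begin{equation}\label{glue}
\mathcal B[X]=a^{-1}R\big(u+S[u](Y)\big)\qquad\text{on }M,
\end{equation}
where
\begin{equation}\label{S}
S[u](Y)=-a^{-3}\!\int_{|h|<\pi/\e}\int\mathcal E(Y-\mathsf P-\mathsf Ry')\,\mathsf R\big[(1+(\psi\times y')_3)(\nabla\chi)u\big](y',z+h)\,dy'dh,
\end{equation}
$\mathsf R(h)=R(z)^{-1}R(z+h)$ and $\mathsf P(h)=a^{-3}\int_0^h\mathsf Re_3$. The kernel in \eqref{S} is not singular. For the straight tube with $\mu=1_D$, the solution is the Rankine vortex $u_R=\min(1,r^{-2})\,e_3\times y$.

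\section{Approximate solutions}

\subsection{Function spaces}
The set
\[
\Sigma=\{(0,0)\}\cup\{(\lambda,k)\in\mathbb C\times\mathbb Z:\ \re\lambda\ge1+\nu|k|+\delta|\im\lambda|\}
\]
is closed under addition. Let $\A$ be the space of finite measures on $\Sigma\cap\{\re\lambda\le A\}$, with values in a Banach space, normed by the total variation. The product is convolution followed by restriction to $\re\lambda\le A$. Since the discarded measures form an ideal, $\A$ is a Banach algebra with unit. With $T_1=\max I'+3$, the \emph{value} of $f\in\A$ is
\[
f(s,\tau)=\int e^{\lambda(\tau-T_1)+iks}\,df(\lambda,k).
\]
For $\re\tau\in I'$, $|\im\tau|\le\delta$ and $|\im s|\le\nu$, the exponential is at most $e^{-\re\lambda}$. So in this region the value is bounded by the norm, and taking values is multiplicative up to $O(e^{-A})$. The derivatives $\p_\tau,\p_s$ are the multipliers $\lambda,ik$. On $\A$ we have
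\begin{equation}\label{mult}
|\lambda|\lesssim L\re\lambda,\qquad\|\p_z\|\le L^{-0.89},\qquad\|\p_t\|\lesssim\e L^{1.1},\qquad\|\p_t^{-1}\p_z\|\le(\e L\nu)^{-1}.
\end{equation}

Let $\mathcal O$ be the complex $\nu^{2/3}$-neighbourhood of $\T\times I'$. Call $F$ \emph{regular} if it is holomorphic and $O(L^C)$ in $\mathcal O$, and each of its derivatives is $O(1)$ on $\T\times I'$. By Lemma \ref{lift} there is then an element $[F]\in\A$ whose value on $\T\times I$ is $F$ up to a negligible error, and all of whose moments $\|(1+|\lambda|+|k|)^j[F]\|$ are $O(1)$. If $F(s,\tau,x)$ is also holomorphic for $x$ in a fixed ball, we lift its Taylor coefficients in $x$ and may substitute small elements of $\A$ for $x$.

We use the following convention. Formulas involving the given curve are first rearranged as identities between functions and are then read in $\A$ in this way. An equation solved in $\A$ therefore holds for the values on $\T\times I$, up to a negligible error. All maps below commute with complex conjugation, so their fixed points have real values.

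We turn to the variable $y$, which ranges over $D$ or over $\{r<103\}$. Let $\mathsf d=\e+|r-1|$, and let $g_n$ be the part of $g$ proportional to $e^{in\theta}$. Define
\begin{gather*}
|g|_0=\int|g|\,dr+\sup\mathsf d|g|+\sup_{r<1/2}r^{-1/10}|g(y)-g(0)|,\\
\|g\|_0=\sum_{j\le10}\e^{3j}\sum_ne^{|n|}|(\nabla^jg)_n|_0,\qquad\|f\|_1=\sum_ne^{|n|}\sup|f_n|+\|\nabla f\|_0 .
\end{gather*}
Here $f$ is continuous and derivatives are taken off the circle $r=1$. We use the same symbols for the norms of $\A$ with values in these spaces. Note that
\begin{equation}\label{mu}
\|\mu-1_D\|_0\lesssim\e,\qquad\|\mu\|_1\lesssim1 .
\end{equation}
A field has \emph{index} $m$ if $\Lie_{\p_\theta}$ acts on it as $im$. Lemma \ref{cauchy} gives the product rules for these norms, and shows that $\D_\perp=e_1\p_1+e_2\p_2$ has a bounded inverse from $\|\cdot\|_0$ to $\|\cdot\|_1$ on indices $|m|\le A$.

\subsection{The curve and the far field}
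Along \eqref{bf} the holonomy of the normal bundle is constant, because its derivative is proportional to $\int(\mathbf t\times\mathbf t_s)\cdot(\mathbf t\times\mathbf t_{ss})\,ds=0$. Hence $\gamma$ has a periodic frame $R_\gamma$ whose twist $\theta_0$ is independent of $s$ and $\tau$; compare \cite{Ha}.

Let $(\Gamma^0,R^0,a_0)$ satisfy $\Gamma^0_s=a_0^{-2}R^0e_3$, be holomorphic with bounded derivatives in $\mathcal O$, and be $O(1/L)$-close to $(\gamma,R_\gamma,1)$ in $C^\infty(\T\times I')$. It will be chosen in section 4. Write $(R^0)^{-1}R^0_s=\Psi^0\times\cdot$ and $\nabla_s=\p_s+\Psi^0\times$. We set
\[
\Gamma=\Gamma^0+R^0b,\qquad R=R^0Q,
\]
where $Q$ is the smallest rotation taking $e_3$ to the direction of $a_0^{-2}e_3+\nabla_sb$. The constraint in \eqref{ansatz} becomes
\[
2a_0^{-2}\big(\p_sb_3+(\Psi^0\times b_\perp)_3\big)+|\nabla_sb|^2=a^{-4}-a_0^{-4}.
\]
Let $\|b\|_*=\|(\br k^2+|\lambda|)b\|$. The weight $\br k+|\lambda|/\br k$ is submultiplicative up to a constant. So, by contraction, the constraint determines $a(\tau)$ and a mean zero $b_3$ as holomorphic functions of $b_\perp$, with $\|b_3\|_*+\|a-a_0\|_*\lesssim\|b_\perp\|_*$.

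For $\|b_\perp\|_*\le L^{-2}$ we obtain in $\A$
\begin{equation}\label{geo}
a-1,\ a_\tau=O(1/L),\qquad\psi=O(\e),\qquad U_3=O(\e),\qquad\varpi=O(\e^{4/3}).
\end{equation}
The Lipschitz constants with respect to $\|b_\perp\|_*$ are $O(1)$, $O(\e)$, $O(\e L)$ and $O(\e^{4/3})$ respectively. For $U_3$ we used that $\gamma_\tau$ is normal to $\gamma$. For $\varpi$ we used $|\lambda|\lesssim(AL)^{1/2}(\br k+|\lambda|/\br k)$.

Let $S^\flat$ be the operator \eqref{S} with $\mathsf R=\mathrm{Id}$, $\psi=0$ and $h\in\R$. Let $S_0^\flat$ be obtained from $S^\flat$ by replacing $z+h$ with $z$, so that $S_0^\flat u=-\D_\perp^{-1}((\nabla\chi)u)$. Put $S_\Gamma=S[u_R]$, and let $\widehat S_\Gamma$ be the horizontal part of its mean over $D$.

\begin{lemma}\label{far}
As holomorphic functions of $Y\in\mathbb C^3$, $|Y|<10$, we have
\[
S-S^\flat=O(\e L),\qquad S^\flat-S^\flat_0=O(|\e k|^{1/2}),\qquad S_\Gamma-\widehat S_\Gamma=O(\e),
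\]
and the Lipschitz constants in $b_\perp$ obey the same bounds. There is a real absolute constant $c_1$ such that
\begin{equation}\label{law}
\widehat S_\Gamma=\tfrac12(L-\ln\br k+c_1)\psi_\perp+\e\,\mathcal C_1 .
\end{equation}
Here $\mathcal C_1$ is bounded and holomorphic for $\|b_\perp\|_*<c$, and its derivative at $0$ is bounded by $C\|\br k^{3/2}b_\perp\|+o(1)\|b_\perp\|_*$. As a function of a smooth framed curve near $\gamma$, $\mathcal C_1$ is also bounded and Lipschitz in $C^\infty$, uniformly in $\e$.
\end{lemma}

\begin{proof}
Since $\gamma$ is embedded, the vector $x=Y-\mathsf P-\mathsf Ry'$ satisfies $\re(x\cdot x)\gtrsim\br h^2$ for $b=0$ and $(s,\tau)\in\mathcal O$. So the kernel can be read in $\A$. We have $\mathsf R-\mathrm{Id}=O(\e h)$ and $\mathsf P-a^{-3}he_3=O(\e h^2)$. Hence the kernel is the sum of three terms: the straight kernel, which is $O(\br h^{-2})$; a term $K_1=O(\e\br h^{-1})$ linear in $\psi$; and a remainder $K_2=O(\e^2)$. This gives the first two bounds.

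Now take $u=u_R$. Then $S^\flat[u_R]=0$, and the tail $|h|>\pi/\e$ is $O(\e)$ with zero horizontal mean. For $|h|\ge1$, replacing $Y$ and $y'$ by $0$ in $K_1$ gains a factor $\br h^{-1}$. What remains is the linear part of $\frac12a^{-3}|\mathsf P|^{-3}\mathsf P\times\mathsf Re_3$, namely $\frac12|h|^{-3}\int_0^hh'\psi_\perp(z+h')\,dh'$. Exchanging the integrations, we see that $K_1$ contributes
\[
\frac14\int_{1<|h|<\pi/\e}\Big(1-\frac{\e^2h^2}{\pi^2}\Big)\frac{\psi_\perp(z+h)}{|h|}\,dh+\int_{|h|<\pi/\e}\big(\mathsf k(Y,h,a)+O(\e^2)\big)\psi(z+h)\,dh,
\]
where $\mathsf k=O(\br h^{-2})$ is independent of $\e$. The first integral does not depend on $Y$, which proves the third bound. Its multiplier is $\frac12(L-\ln\br k)+\mathrm{const}+O(\br k^{-1}+|\e k|)$. The multiplier of the second is $\int\mathsf k(Y,h,1)\,dh+o(1)$. The construction is equivariant under $O(2)$ acting on the $y$-plane, if $\psi$ and velocities are treated as axial vectors. So the horizontal mean of the last matrix maps $\psi$ to a real multiple of $\psi_\perp$. This defines $c_1$.

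It remains to differentiate $K_2$ at $b=0$. It is a combination, with coefficients $O(\br h^{-2})$, of $\mathsf R'=\mathsf R-\mathrm{Id}-a^{-3}\int_0^h\psi\times\cdot$ and its averages in $h$, and of terms at least quadratic in $\psi$, $\mathsf R-\mathrm{Id}$ and its averages. The variation of $Q$ is $\vartheta\times\cdot$, where $\vartheta=a_0^2e_3\times\nabla_sb$. Therefore, with $\sigma=\e h$ and $\vartheta,\Psi^0$ viewed as skew matrices, the variations of $\mathsf R$ and $\mathsf R'$ are
\[
\mathsf R\vartheta(s+\sigma)-\vartheta(s)\mathsf R,\qquad(\mathsf R-\mathrm{Id})\vartheta(s+\sigma)-\vartheta(s)(\mathsf R-\mathrm{Id})-\int_s^{s+\sigma}[\Psi^0,\vartheta].
\]
They are bounded by $|\sigma|^{1/2}\|\br k^{3/2}b\|$ and $|\sigma|^{3/2}\|\br k^{3/2}b\|$, because the terms of order $\sigma\vartheta(s)$ cancel in the second expression. Integrating in $h$, the variation of $\int K_2$ is $O(\e)\|\br k^{3/2}b\|+O(\e^2L)\|b\|_*$. The same formulas, read for smooth functions, give the last statement.
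\end{proof}

\subsection{The core}
We now solve for everything except three slow unknowns. These are $b_\perp$, the function $w$, and a radial vector field $\xi$ on $D$ which measures the volume inside the vortex surfaces. Let $\chi_*(r)$ equal $1$ for $r\le101$ and $0$ for $r\ge102$. Consider the system
\begin{gather}
\tilde u=\D_\perp^{-1}\chi_*\big[2\mu Y_3-\nabla w\wedge\nabla Y-2\cdot1_De_3-(\D_Y-\D_\perp)u\big],\qquad u=u_R+\tilde u,\label{c1}\\
\bar J=1+\dv\xi\quad\text{in }D,\label{c2}\\
\tilde U+U_3e_3+l+a^3\eta_t+\varpi\times Y+a^2a_tY+\Omega\p_\theta Y+WY_3=\operatorname{vec}\big(u+S[u](Y)\big)\quad\text{in }D.\label{c3}
\end{gather}
Here $\operatorname{vec}$ is the vector part, $\tilde U$ is horizontal and independent of $y$, and $l$ is a radial field. We put $\mathsf h=(\Omega-1)y$. The unknown is
\[
\mathbf x=(\tilde u,\eta,\mathsf h,W,l,\tilde U-\widehat S_\Gamma),
\]
measured in $\|\cdot\|_1$. We require that $\bar\eta$ be radial and that $\int_D\eta_\perp=0$. By \eqref{kin}--\eqref{glue}, equation \eqref{lag} holds when $\tilde U=U_\perp$ and $l=0$. For a radial function $f$, let $\mathcal If$ be the radial field with divergence $f$.

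\begin{lemma}\label{core}
Let $\|b_\perp\|_*\le L^{-2}$, $\|(\xi,w)\|_1\lesssim\e$ and $w|_{r=1}=0$. Then \eqref{c1}--\eqref{c3}, projected on the indices $|m|\le A$, has a solution with $\|\mathbf x\|_1\lesssim\e$, and
\begin{equation}\label{out}
(\mathsf h,W)=(-2\xi,w)+g^0+\mathcal T\p_z\mathcal Iw+\mathsf e,\qquad\tilde U=\widehat S_\Gamma+c_2\psi_\perp+\mathsf e' .
\end{equation}
Here $c_2$ is a real absolute constant, $\mathcal T$ is a bounded linear operator which is Lipschitz in $a$, and $g^0$ is independent of $(b_\perp,\xi,w)$ with all moments $O(\e)$. For $b_\perp=0$ we have $\mathsf e,\mathsf e'=O(\e^{4/3})$. Their increments satisfy
\[
\|\Delta\mathsf e\|_1\lesssim\e L\|\Delta b_\perp\|_*+\e^{1/3}\|\Delta(\xi,w)\|_1,\qquad\|\Delta\mathsf e'\|\lesssim o(\e)\|\Delta b_\perp\|_*+\e^{1/3}\|\Delta(\xi,w)\|_1 .
\]
Finally, $\nabla(\eta-\bar\eta)$ and its $\theta$-derivatives are $O(\e)$ in $\A$ with values in $L^\infty$.
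\end{lemma}

\begin{proof}
Expanding about the straight Rankine vortex, write the system as
\[
\mathcal P\mathbf x=\mathbf d+\mathcal P_1\mathbf x+\mathcal Q .
\]
The operator $\mathcal P$ consists of the terms linear in $\mathbf x$ without $\p_z$ or $\p_t$, including $S_0^\flat\tilde u$. The operator $\mathcal P_1$ consists of the linear terms with $a^3\p_z$ and of $S^\flat-S_0^\flat$. The data $\mathbf d$ are the terms linear in $(\mu-1_D,\psi,U_3,S_\Gamma(y)-\widehat S_\Gamma,\xi,w)$, and $\mathcal Q$ is the rest. Both operators preserve the index, and $\mathcal P_1=O(|\e k|^{1/2})=o(1)$.

\emph{Step 1: $\mathcal P^{-1}$ is bounded.} The first equation gives $\tilde u$ as a bounded function of $\eta$ and of the right-hand side. The part due to $\eta$ is
\[
\eta_\perp\cdot\nabla u_R-\mathsf K\eta_\perp,\qquad\mathsf K\eta_\perp=2e_3\times\nabla\Delta^{-1}\dv(1_D\eta_\perp),
\]
and it is annihilated by $S_0^\flat$. On index $0$, the second equation gives $\bar\eta$, and the three components of the third give $l$, $\mathsf h$ and $W$.

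On an index $m\ne0$, the left side of the third equation is $\tilde U+(im+\mathsf K)\eta_\perp+im\eta_3e_3$. On $D$, the bounded operator $\mathsf K$ maps every field to a divergence free field. It maps divergence free fields to multiples of $\nabla(r^{|m|}e^{im\theta})$, and acts on this field as $-i\operatorname{sgn}m$. Thus $\mathsf K^2(\mathsf K+i\operatorname{sgn}m)=0$. So $im+\mathsf K$ is uniformly invertible for $|m|\ge2$. For $|m|=1$ its kernel consists of constants. Its range consists of the fields of mean zero, since the mean of $\mathsf K\eta_\perp$ is that of $e_3\times\eta_\perp$. Hence $\tilde U$ is the mean of the right-hand side, and $\eta_\perp$ is determined.

\emph{Step 2: the nonlinear terms.} In \eqref{dirac} and in $J$, two $y$-derivatives are multiplied only in the form $\nabla f\wedge\nabla g$. By Lemma \ref{cauchy} and \eqref{mu}, the terms of $\mathcal Q$ that are polynomials of degree at least two in $(\mathbf x,\psi,\mu-1_D,w)$ are $O(\e^2)$ and $O(\e)$-Lipschitz, with the loss of one factor $\br m$. The other terms involve $\eta_t$, $\varpi$, $a_t$ or the remainders in $S$. By \eqref{mult}, \eqref{geo} and Lemma \ref{far}, they are $O(\e^{4/3})$ and $O(\e^{1/3})$-Lipschitz in $(\mathbf x,\e b_\perp)$.

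Since $\e A=o(1)$, the contraction principle gives a solution $\mathbf x=(\mathcal P-\mathcal P_1)^{-1}\mathbf d+\mathbf x'$. Here $\br m^{-1}\mathbf x'$ is $O(\e^{4/3})$ and $O(\e^{1/3})$-Lipschitz in $(\xi,w,\e b_\perp)$.

\emph{Step 3: the linear response.} The datum $\xi$ has the exact response $\eta=\xi$, $\tilde u=-\min(1,r^{-2})e_3\times\eta$, $\mathsf h=-2\xi$, $W=0$. Indeed, a pure swirl which keeps the circulation of each circle solves \eqref{dirac} for a straight tube with $w=0$, whatever its dependence on $z$.

For the datum $w$, the operator $\mathcal P^{-1}$ gives $\tilde u=we_3$ and $W=w$. Applying $\mathcal P_1$ to this gives only the term $-a^3\p_z\mathcal Iw$ in \eqref{c1}. This defines $\mathcal T$.

For the remaining data at $b_\perp=0$, all moments are $O(\e)$, so $\mathcal P_1$ changes the response by $O(\e^{3/2})$. We let $g^0$ be the $(\mathsf h,W)$-component of their image under $\mathcal P^{-1}$. The $\tilde U$-component of $\mathcal P^{-1}\mathbf d$ comes from $\psi$ alone, and equals $c_2\psi_\perp$ by $O(2)$-equivariance. The data of index $\pm1$ do not include $U_3$, so they are $O(\e)$-Lipschitz in $b_\perp$. As $\mathcal P_1=o(1)$, we obtain \eqref{out} with the stated bounds.

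\emph{Step 4: the gradient bound.} Step 1 also holds when $\mathsf d$ is replaced by $1$ in the norms. So $\mathcal P-\mathcal P_1$, with the term $a^3\eta_t$ added, is invertible for these norms. On nonzero indices all other terms are $O(\e)$ in them, after division by $\br m$. For the polynomial terms this is because they are $O(\e^2)$ in the original norms and $\mathsf d\ge\e$. The others are piecewise smooth data or holomorphic functions of $Y$. This proves the last statement.
\end{proof}

\section{The reduction}

It remains to choose $(\xi,w,b_\perp)$ so that \eqref{twist} holds, $l=0$ and $\tilde U=U_\perp$.

\subsection{Axial waves}
For given $g=(g_1,g_2)$ put $(\mathsf h,W)=(-2\xi,w)+g$, and consider
\begin{equation}\label{wave}
\begin{cases}
\p_t\dv\xi+\p_z\big(W(1+\dv\xi)\big)=0,\\
\p_t(a^{-3}\nabla w)+a^{-3}\p_z(2\mu\mathsf h+W\nabla w)=0,\qquad w|_{r=1}=0 .
\end{cases}
\end{equation}
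The first equation is conservation of volume. The second is \eqref{twist} multiplied by $-2\mu y$.

\begin{lemma}\label{axial}
Let $g=g^0+g'$ with $\|g'\|_1\le\e L^{-2}$. Then \eqref{wave} has a solution in $\A$ with no mass at $(0,0)$ and $\|(\xi,w)\|_1\lesssim\e$. It is $O(L^2)$-Lipschitz in $(g',\e b_\perp)$. Moreover $\dv\xi=O(1/(L\nu))$ in $\A$ with values in $L^\infty$.
\end{lemma}

\begin{proof}
Write the system as
\begin{align*}
\p_t\dv\xi+\p_zw&=-\p_zg_2-\p_z(W\dv\xi),\\
\p_t\nabla w-4\p_z\xi&=-2\p_zg_1-\p_z\big(W\nabla w+2(\mu-1)\mathsf h\big)+3a^{-1}a_t\nabla w .
\end{align*}
Let $\mathsf N=|\lambda|/\re\lambda\lesssim\min(L,|\lambda|)$. By Lemma \ref{bessel}, the inverse of the left side has norm $\lesssim\mathsf N^{8/5}/(\e^2L|\lambda|)$ from $\|\cdot\|_0$ to $\|\cdot\|_1$.

To treat the first terms on the right, use the unknowns $\xi-g_1/2$ and $w+\mu g_2$. The new sources are $\p_t\dv g_1$, $\p_t\nabla(\mu g_2)$ and $(1-\mu)\p_zg_2$. By \eqref{mu} they are $O(\e^2L|\lambda|)\|g\|_1$. So the response to $g$ is $O(\|\mathsf N^{8/5}g\|_1)=O(\e)$.

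On a ball of radius $O(\e)$, the remaining terms give a map with Lipschitz constant
\[
\lesssim\sup\frac{\mathsf N^{8/5}\,\e^2\br k}{\e^2L|\lambda|}\lesssim\frac{L^{3/5}}{L\nu}=o(1).
\]
The contraction principle gives the solution and its Lipschitz dependence. The last statement follows from $\dv\xi=-\p_t^{-1}\p_z(W(1+\dv\xi))$ and \eqref{mult}.
\end{proof}

\subsection{The equation of the curve}
Let $\mathsf n(k)=1-(\ln\br k-c_1-2c_2)/L$ and $\Psi=\psi/(\e a^3)$. By \eqref{law} and \eqref{out}, the equation $U_\perp=\tilde U$ reads
\begin{equation}\label{curve}
(R^{-1}\Gamma_\tau)_\perp-\frac a2\,\mathsf n(k)\Psi_\perp-\frac{\mathcal C_1}{La^2}=\frac{\mathsf e'}{\e La^2}.
\end{equation}
Write $\mathsf j=e_3\times\cdot\,$. The variation of $\Psi_\perp$ at $b=0$ is $a_0^2\mathsf j(\p_s+\Psi_3^0\mathsf j)^2b_\perp$ plus an operator of order zero in $b_\perp$. The variation of $(R^{-1}\Gamma_\tau)_\perp$ is $\p_\tau b_\perp$, plus an operator of order zero, plus $\nabla_sb$ multiplied by the tangential velocity of $\Gamma^0$.

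We now choose $\Gamma^0$. The left side of \eqref{curve} differs from the binormal operator by $1/L$ times a map that is uniformly bounded and Lipschitz in $C^\infty$. The binormal operator, linearized at $\gamma$, is $\p_\tau-\frac12\mathsf j(\p_s+\theta_0\mathsf j)^2$ plus an operator bounded on every $H^j(\T)$. Its Cauchy problem is solvable in $C^\infty$ on a neighbourhood of $I'$. Starting from $\gamma$, each correction by this linear problem reduces the residual by a factor $1/L$. We make $100$ corrections. We then apply a smooth Fourier cutoff in $(s,\tau)$ at frequency $\nu^{-1/2}$, and restore constant speed and orthonormality of the frame. This changes the framed curve by less than any power of $1/L$, and makes it holomorphic with bounded derivatives in $\mathcal O$. The result $(\Gamma^0,R^0,a_0)$ has the properties required in section 3, and the left side of \eqref{curve} at $b=0$ is $L^{-100}$ times a regular function.

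Since $\Psi^0_3-\theta_0$ and the tangential velocity of $\Gamma^0$ are $O(1/L)$, equation \eqref{curve} takes the form
\begin{equation}\label{curve2}
\mathcal Mb_\perp:=\p_\tau b_\perp-\tfrac12a_0^3\,\mathsf n(k)\,\mathsf j(\p_s+\theta_0\mathsf j)^2b_\perp=\mathcal Zb_\perp+\mathsf r(b_\perp)+\frac{\mathsf e'}{\e La^2}.
\end{equation}
The linear operator $\mathcal Z$ is bounded on $\A$ and is composed of products and multipliers. The map $\mathsf r$ is bounded and holomorphic for $\|b_\perp\|_*<c$, with $\mathsf r(0)=O(L^{-100})$ and
\begin{equation}\label{r}
\|\mathsf r'(0)b_\perp\|\lesssim L^{-1}\|\br k^{3/2}b_\perp\|+o(L^{-1})\|b_\perp\|_* .
\end{equation}

On the eigenspaces of $\mathsf j$, the symbol of $\mathcal M$ is
\[
\mathsf s=\lambda\pm ia_0(\tau)^3\mathsf p_\pm,\qquad\mathsf p_\pm=\tfrac12\mathsf n(k)(k\pm\theta_0)^2 .
\]
Put $\mathsf g=\re\lambda+k^2/L$. We claim that $|\mathsf s|\gtrsim\mathsf g$ in $\mathcal O$. There $\im a_0=o(1/L)$, so the definition of $\Sigma$ gives $|\mathsf s|\gtrsim\re\lambda+\delta\mathsf p_\pm$. This suffices for $|k|\le\e^{-2/3}$, where $\mathsf n\ge1/4$. For larger $k$ we have $\mathsf n\ge1/L$ by \eqref{mult}, so $\mathsf p_\pm\gtrsim k^2/L\gg|\lambda|$. The claim follows. The $\tau$-derivatives of $\mathsf s$ are $O(\br k^2/L)$, so $\mathsf g/\mathsf s$ is regular, uniformly in $(\lambda,k)$.

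Define $\mathcal R_0f$ and $\mathcal R_1f$ by multiplying the $(\lambda,k)$-component of $f$ by $[1/\mathsf s]$ and by $[\p_\tau(1/\mathsf s)]$ respectively. Then $\mathcal M\mathcal R_0f=f+\mathcal R_1f$ holds for the values, up to a negligible error, and $\|\mathsf g\mathcal R_jf\|\lesssim\|f\|$. In particular, $b_\perp=\mathcal R_0f$ satisfies
\begin{equation}\label{gain}
\|b_\perp\|_*\lesssim L\|f\|,\qquad\|\br k^{3/2}b_\perp\|\lesssim(L/\nu)^{1/2}\|f\| .
\end{equation}

\subsection{Proof of Proposition \ref{app}}
Fix a large constant $\Lambda$ such that $\mathcal Z\mathcal R_0-\mathcal R_1$ has norm at most $1/2$ on measures supported in $\re\lambda\ge\Lambda$. Let $[1]_\Lambda$ be a lift of the constant $1$ with such a support. Given $f$ supported there and $g'$, let $b_\perp=\mathcal R_0f$, define $(\xi,w)$ by Lemma \ref{axial}, and apply Lemma \ref{core}. We solve
\[
f=(\mathcal Z\mathcal R_0-\mathcal R_1)f+[1]_\Lambda\Big(\mathsf r(b_\perp)+\frac{\mathsf e'}{\e La^2}\Big),\qquad g'=\mathsf e+\mathcal T\p_z\mathcal Iw
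\]
in the ball $\|f\|+\e^{-1}L^{-10}\|g'\|_1\le L^{-20}$.

The first equation of \eqref{wave} gives
\[
\p_z\mathcal Iw=-\p_t\xi-\p_z\mathcal I(W\dv\xi)-\p_z\mathcal I(g_2^0+g_2') .
\]
So the right side of the equation for $g'$ is $O(\e^{4/3})$ at the origin, $o(1)$-Lipschitz in $g'$ and $O(\e L^2)$-Lipschitz in $f$. By \eqref{r}, \eqref{gain} and Lemma \ref{core}, the term with $[1]_\Lambda$ is $O(L^{-100})$ at the origin, $o(1)$-Lipschitz in $f$ and $O(\e^{-2/3}L)$-Lipschitz in $g'$. Hence the map is a contraction of the ball. At its fixed point, the functions $(\mathsf h,W)$ of \eqref{out} and \eqref{wave} coincide, and $\tilde U-U_\perp$ is negligible.

Solve $q=\p_t^{-1}\p_z(a^{-3}\Omega-qW)$ in $\A$ by a Neumann series, using \eqref{mult} and the norm $\sum_{j\le8}\e^{3j}\sup|\nabla^j\cdot|$. The field $a^{-3}\nabla w+2\mu qy$ solves $\p_t(\cdot)+\p_z(W\,\cdot)=0$ and so vanishes.

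Now pass to values. Let $\Gamma=\Gamma^0+R^0b$ and $R=R^0Q$ be the actual curve and frame determined by the value of $b$. Define $\Theta$ as the value of $a^{-3}\Omega-qW$ plus the product of the values of $q$ and $W$. Then \eqref{twist} holds exactly and $\Theta-a^{-3}\Omega$ is negligible. The discarded indices $|m|>A$ are negligible because of the weights $e^{|n|}$. So by \eqref{kin}--\eqref{glue}, $E[X]=-a^{-2}Rl$ up to a negligible error.

We show that $l=l_0e_r$ is negligible. The divergence of the Eulerian field $(\p_t+V\cdot\nabla)X$ is $J^{-1}(J_t+\p_\theta(\Theta J)+\p_z(WJ))$. After multiplication by $J$, its mean over $\theta$ is negligible by \eqref{c2} and \eqref{wave}. The Biot--Savart velocity is divergence free. Integrating in $r$, we conclude that
\[
r\,l_0\,n_1+\p_z\int_0^rl_0\,n_2\,r'dr'
\]
is negligible, where $n_1$ and $n_2$ are the $\theta$-means of $e_r\cdot(r^{-1}\p_\theta Y\times Y_3)$ and $a^3e_r\cdot(Y_1\times Y_2)$. We have $n_1=1+o(1)$ and $n_2,\p_zn_2=o(1)$, since $\bar\eta_3=0$. The $z$-frequencies of $l_0$ are less than $1$, so $\sup_z|\p_zl_0|\le\sup_z|l_0|$ by Bernstein's inequality. Hence $rl_0$, and therefore $l$, is negligible.

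Finally, $\dv\bar\eta=\dv\xi+O(\e)$ in $L^\infty$ by \eqref{c2}, so $\nabla\bar\eta=o(1)$. The remaining bounds in \eqref{pt1} follow from \eqref{geo} and Lemma \ref{core}. For $\mathsf m(r)$ take a multiple of $\e1_{r<2}$ plus the total variations, at the radius $r$, of the measures $\nabla\bar\eta$, $\nabla W$, $\nabla\mathsf h$, $\nabla w$ and $\mu-1_D$. Then \eqref{pt2} and \eqref{pt3} follow from the definition of $|\cdot|_0$. The bounds on $\Gamma$ and $R$ follow from $\|b\|_*\lesssim L^{-19}$. \qed

\section{The linearized problem}

From now on $X,V,\omega,a$ are those of Proposition \ref{app}, $E=E[X]$ and $Z=(\p_z,\p_t)$. The symbols $\nabla$ and $\dv$ now refer to $(y,z)$. We extend $\Theta-a^{-3}$ and $W$ to $r>1$ in the same way as $\eta$. A \emph{shift} is a complex translation of $(z,t)$ in all coefficients, of size at most $c\nu/\e$. It changes $a$ by $O(\e)$.

\begin{lemma}\label{holo}
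$\mathcal B[X+\Xi]\in H^3(M)$ is holomorphic in the shift and in $\Xi$ for $\|\Xi\|_{H^3}<\e^C$, and is bounded by $\e^{-C}$. After reducing $c$, the shifts of $E$ are negligible in $C^4$.
\end{lemma}

\begin{proof}
Extend $\Xi$ like $\eta$ and include it in $Y$. By \eqref{pt1}, the coefficients of $\D_Y$ differ by $o(1)$ in $L^\infty$ from those of $\D_\perp+e_3\p_z$. For sources supported in $r\le102$, the inverse of the latter operator on $\R^2\times\T_\e$ is uniformly bounded from $L^2$ to $H^1(r<103)$. So \eqref{dirac}, with the perturbation cut off by $\chi_*$, is solved by a Neumann series in the norm $\sum_{j\le2}\e^{Cj}\|\nabla^j\cdot\|_{H^1}$. Now use \eqref{glue}. For $\Xi=0$ the same argument gives a bound $\e^{-C}$ in $H^7$. Since $E$ is negligible for real shifts, the two constants theorem and interpolation give the last statement.
\end{proof}

Let $\mathcal K=a^{-1}D\mathcal B[X]$. We study the equation
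\begin{equation}\label{lin}
(\p_t+V\cdot\nabla)\Xi-\mathcal K\Xi=F\quad\text{on }M\times[t_0,t_1],\qquad\Xi(t_0)=0,
\end{equation}
where $[t_0,t_1]$ corresponds to $I=[\tau_0,\tau_1]$.

\subsection{Eulerian form}
Let $G=J(DX^tDX)^{-1}$. We modify it by a cutoff in $101\le r\le102$, so that it equals $G_0=\operatorname{diag}(a^{-2},a^{-2},a^4)$ for $r\ge102$. Write $\Xi=\phi\cdot\nabla X$. The corresponding variation of the vorticity is $-d\,i_\phi\omega$. Define a one-form $v\in L^2(\R^2\times\T_\e)$ and a vector density $p$ by
\[
v=-i_\phi\omega+d\varphi,\qquad p=Gv,\qquad\dv p=0 .
\]
This is possible because $G-G_0=o(1)$. The field $J^{-1}p\cdot\nabla X$ is a local solution of the div-curl system for this vorticity. As in \eqref{glue},
\[
D\mathcal B[X]\Xi=\phi\cdot\nabla\mathcal B[X]+(J^{-1}p+\mathcal Sv)\cdot\nabla X,
\]
where $\mathcal Sv$ is the term given by $S$. Hence \eqref{lin} becomes
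\begin{equation}\label{phi}
(\p_t+\Lie_V)\phi=a^{-1}(J^{-1}p+\mathcal Sv)+f,\qquad f\cdot\nabla X=F-\phi\cdot\nabla E .
\end{equation}
With $B=-(\p_t+V\cdot\nabla)\varphi$, this implies
\begin{equation}\label{v}
(\p_t+\Lie_V)v+(aJ)^{-1}i_p\omega+dB=-i_{f+a^{-1}\mathcal Sv}\,\omega .
\end{equation}
These identities extend to complex shifts by analytic continuation.

\begin{lemma}\label{small}
$\|\mathcal Sv\|_{L^2(M)}\lesssim\e\|v\|_{L^2}$, uniformly in the shift.
\end{lemma}

\begin{proof}
On the support of $\nabla\chi$, the frame components of the local solution are $u^\flat+O(\e)v$, where $u^\flat=(v_1,v_2,a^3v_z)$. Let $\D^\flat=\D_\perp+a^3e_3\p_z$. For $r\ge2$, $\D^\flat u^\flat$ is the divergence of a field $O(\e)v$ supported in $r\le102$. On the core $S^\flat[u^\flat]=-(\D^\flat)^{-1}((1-\chi)\D^\flat u^\flat)$, which is therefore $O(\e)\|v\|$.

The kernel of $S-S^\flat$ is $O(\e\br h^{-1})$, and its derivatives in $y'$ and $h$ are $O(\e\br h^{-2})$. So up to $O(\e)\|v\|$ it acts only on $\int(\nabla\chi)u^\flat dy'$. The scalar part of this integral is $-a^2\p_z\int\chi p^z\,dy'+O(\e)v$. The axial part is $\int\nabla_y\chi\wedge\nabla_y\varphi=0$. The horizontal part is $a^3\p_z\int(\nabla\chi\times e_3)\varphi\,dy'$, and the last integral is bounded by $v$ by Poincar\'e's inequality. An integration by parts in $h$ finishes the proof.
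\end{proof}

\subsection{The linear estimate}
Let
\[
n_0=\e^{-1}L^{-19/20},\qquad\rho(t)=c\nu\e^{-1}e^{-(\tau-\tau_0)},\qquad\Xi_\alpha=e^{-n_0(\tau-\tau_0)}\frac{\rho^{|\alpha|}}{\alpha!}Z^\alpha\Xi,
\]
with $c$ so small that shifts of size $10\rho$ are allowed. Let $N=\lceil\e^{-C_0}\rceil$, where $C_0$ is fixed below. Let $\mathcal Y$ be the space of $\Xi$ such that each $Z^\alpha\Xi$, $|\alpha|\le N$, is continuous in $H^3(M)$ and vanishes at $t_0$. Its norm is
\[
\|\Xi\|_{\mathcal Y}=\sum_{|\alpha|\le N}\sup_t\|\Xi_\alpha\|_{H^3}.
\]

\begin{proposition}\label{linear}
For $F\in\mathcal Y$, the solution of \eqref{lin} satisfies $\|\Xi\|_{\mathcal Y}\le\e^{-C}\|F\|_{\mathcal Y}$.
\end{proposition}

\begin{proof}
Write $\mathsf F$ for any quantity bounded by $\e^{-C}(\|F\|_{\mathcal Y}+e^{-cA}\|\Xi\|_{\mathcal Y})$. It suffices to prove $\|\Xi\|_{\mathcal Y}\le\mathsf F$.

\emph{Step 1: high orders.} Since $V$ is tangent to $\p M$ and $\mathcal K$ is bounded, \eqref{lin} is well posed in $H^3(M)$. Divide it by $\Theta$ before applying $Z^\alpha$. Then the commutators contain no $\theta$-derivative, the $Z^\alpha\Xi$ solve a closed system of the same type, and $\Xi\in\mathcal Y$.

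Use on $H^3$ the norm $\sum_j\e^{Cj}\|\nabla^j\cdot\|_{L^2}$, and let $x_n=\sum_{|\alpha|=n}\sup_t\|\Xi_\alpha\|$. The equation for $\Xi_\alpha$ has the damping term $\e^2L(n_0+n)\Xi_\alpha$. For $\beta\neq0$, the coefficients $\rho^{|\beta|}Z^\beta(\Theta^{-1},\Theta^{-1}W)/\beta!$ are $O(\e10^{-|\beta|})$. Also $(Z_i\Xi)_\alpha=\rho^{-1}(\alpha_i+1)\Xi_{\alpha+e_i}$. The transport estimate and Lemma \ref{holo} give
\[
\e^2Ln\,x_n\lesssim(\e^2\nu^{-1}n+\e^{-C_1})\sum_{j\ge0}4^{-j}x_{n-j}+\e^{-C_1}\|F\|_{\mathcal Y},
\]
with $C_1$ independent of $N$. Take $C_0=C_1+3$. By induction, $x_n\lesssim2^{N/4-n}\|\Xi\|_{\mathcal Y}+\|F\|_{\mathcal Y}$ for $n\ge N/4$. Thus
\begin{equation}\label{tail}
\sum_{N/2\le|\alpha|\le N}\sup_t\|\Xi_\alpha\|_{H^3}\le\mathsf F .
\end{equation}

\emph{Step 2: the generating function.} Regard $\boldsymbol\Xi=\sum_{|\alpha|\le N-2}\Xi_\alpha\zeta^\alpha$ as a function with values in the Hardy space of the unit bidisc. Put
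\[
\N=\e^2L(n_0+\zeta\cdot\nabla_\zeta).
\]
Shift all coefficients and operators by $\rho(t)\zeta$, and replace $\p_t$ by $\p_t+\N$, also in $Z$. On shifted coefficients $\p_t+\N$ acts as the shifted time derivative, so all identities above persist. The shifted operators are holomorphic for $|\zeta_i|<10$. Hence they obey the same bounds on the Hardy space, and on its versions weighted by fixed powers of $\N$.

The function $\boldsymbol\Xi$ satisfies the shifted equation \eqref{lin} and the relation
\begin{equation}\label{Z}
Z\boldsymbol\Xi=\rho^{-1}\nabla_\zeta\boldsymbol\Xi,
\end{equation}
up to terms of degree at least $N-2$. By \eqref{tail} and the geometric decay of Taylor coefficients, these terms are bounded by $\mathsf F$ in $H^3$. Here $\p_\theta\Xi_\alpha$ is estimated from the equation. We include these errors in $f$ and define $\phi,v,p,B$ from $\boldsymbol\Xi$ by the shifted formulas. Then \eqref{phi} and \eqref{v} hold with $f$ bounded by $\mathsf F$ in $L^2_tH^3$. The relation \eqref{Z} passes to $\phi$ and $v$ modulo $\mathsf F$, because $Z-\rho^{-1}\nabla_\zeta$ commutes with shifted operators.

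Below, $\|\cdot\|$ is the $L^2$ norm in $(y,z,t,\zeta)$, and
\[
\varkappa=L^{-1/20},\qquad\mathsf E^2=\|\N^{1/2}v\|^2+\|v(t_1)\|^2,\qquad\mathsf D=\varkappa\mathsf E+\mathsf F .
\]
We write $F_0$ for any term with $\|\N^{-1/2}F_0\|\lesssim\mathsf D$. Since $\e\le\varkappa\N$ and $\e/\rho\lesssim\varkappa\e^2L$, both $\e v$ and $\e Zv$ are such terms.

\emph{Step 3: the energy inequality.} Put $D_t=\p_t+\N+\Lie_V$. We have $\dv D_tp=0$ and $D_tG=O(1)$. So \eqref{v} gives an equation $\dv(G\,dB)=\dv(\cdots)$ whose right side is bounded by $v$ and $f$. Hence $dB$, $D_tv$ and $D_tp$ are bounded by $v$ and $f$ in the weighted $L^2$ norms, and the same holds after applying $\p_z$ or $\Lie_{\p_\theta}$. Solving the definition of $D_tv$ for $\Lie_{\p_\theta}v$, we see that $\e\Lie_{\p_\theta}v$ is also of type $F_0$.

On the strip $\frac12<r<\frac32$ we use polar components, and we define
\[
\Pi=\big(p^r,\ \p_\theta B,\ \p_zB,\ (D_tp)^r\big).
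\]
As $p$ and $D_tp$ are divergence free, $\e\Pi$ and $\e\p_r\Pi$ are of type $F_0$.

Let $\mathsf m$ now stand for any axisymmetric coefficient that is supported in the strip and bounded by $C\mathsf m(r)$. With the real, unshifted $a(t)$, let
\[
\sigma=\p_t+\N+a^{-3}\Lie_{\p_\theta},\qquad\omega_*=2a^{-1}1_D\,dy_1\wedge dy_2,
\]
and let $G_0$ be unshifted as well. By Proposition \ref{app} and Lemma \ref{small}, $G=G_0+O(\e)+\mathsf m$ and
\begin{equation}\label{model}
\sigma v+i_p\omega_*+dB=F_0+\mathsf m\,p^r+(\mathsf m\,v)\,dr .
\end{equation}
The special form of the last two terms holds because $\omega$ has the factor $dr$, and because only the radial derivatives of $\Theta$ and $W$ are large. The tangential components of \eqref{model} and the definition of $D_t$ give, on the strip,
\begin{equation}\label{three}
\begin{gathered}
\sigma v_\theta=-2a^{-1}1_Drp^r-\p_\theta B+\mathsf mp^r+F_0,\\
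\sigma v_z=-\p_zB+\mathsf mp^r+F_0,\qquad\sigma p^r=(D_tp)^r+F_0 .
\end{gathered}
\end{equation}
Now $v_r$ is a combination of $p^r,v_\theta,v_z$, and $[\sigma,G]=O(\e)$. Therefore
\begin{equation}\label{sv}
\sigma v=\mathsf c\,\Pi+F_0\quad\text{on the strip, with $\mathsf c$ bounded and axisymmetric.}
\end{equation}

Pair \eqref{model} with $p$ and take the real part. The terms $i_p\omega_*$ and $dB$ drop out. Since $\p_tG_0=O(\e^2)$, we have $\re\langle\sigma v,G_0v\rangle\gtrsim\mathsf E^2$. Using \eqref{sv}, we get
\begin{equation}\label{en}
\mathsf E^2\lesssim\mathsf D\mathsf E+\sum|\langle\mathsf c_1\Pi,\mathsf c_2v\rangle|,
\end{equation}
a finite sum in which $\mathsf c_1,\mathsf c_2$ are axisymmetric, one of them of type $\mathsf m$ and the other bounded. By \eqref{pt3} and Hardy's inequality,
\begin{equation}\label{hardy}
\mathsf m(r)\,(\Pi-\Pi_1)\ \text{is of type }F_0,\qquad\text{where }\Pi_1=\Pi|_{r=1}.
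\end{equation}

\emph{Step 4: the trace estimate.} Rotate the variable $\theta$ by $\int a^{-3}dt$, so that $\sigma=\p_t+\N$. Extend $\Pi$ and $F_0$ by zero to $t\in\R$. Extend $v$ and $p^r$, as they occur on the left of \eqref{three} and \eqref{sv}, by zero for $t<t_0$ and by solving $\sigma(\cdot)=0$ for $t>t_1$. These identities then hold on $\R$, and still $\|\N^{1/2}(v,p^r)\|\lesssim\mathsf E$.

After a Fourier transform in $t$, $\sigma$ is a multiplier with $|\sigma|\ge\N$. Freeze the coefficients outside $[t_0,t_1]$. By Cauchy's estimates, an axisymmetric coefficient $\mathsf c$ satisfies $[\sigma,\mathsf c]=O(\e\sup|\mathsf c|)$. By interpolation and duality it acts on the norms $\||\sigma|^{\pm1/2}\cdot\|$ with norm $\lesssim\sup|\mathsf c|$, for each fixed $r$.

We claim that
\begin{equation}\label{trace}
\mathsf T^2:=\e\||\sigma|^{-1/2}\Pi_1\|^2\lesssim\varkappa\mathsf E^2+\varkappa^{-1}\mathsf D^2 .
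\end{equation}
Let $\Phi$ be either $2a^{-1}rp^r+\p_\theta B$ on $r<1$, or one of $\p_\theta B$, $\p_zB$, $(D_tp)^r$ on $r>1$. Their traces determine $\Pi_1$. By \eqref{three} and \eqref{hardy},
\[
\Phi=\sigma v'+\mathsf m\Pi_1+F_0,\qquad\|\N^{1/2}v'\|\lesssim\mathsf E .
\]
For each time frequency and each monomial in $\zeta$, put $\ell=\e|\sigma|/(\varkappa\N)\ge\e/\varkappa$. If $\ell\ge1/2$, the ordinary trace inequality gives
\[
\e|\sigma|^{-1}|\Phi(1)|^2\lesssim\varkappa^{-1}\N^{-1}\|\e(\Phi,\p_r\Phi)\|^2_{L^2_r}.
\]
If $\ell<1/2$, compare $\Phi(1)$ with the average of $\Phi$ over the adjacent interval of length $\ell$. This gives
\[
\frac{\e|\Phi(1)|^2}{|\sigma|}\lesssim\varkappa\N\|v'\|_{L^2_r}^2+\frac{\varkappa}{\N}\|F_0\|_{L^2_r}^2+\frac{\|\e\p_r\Phi\|_{L^2_r}^2}{\varkappa\N}+\frac\e{|\sigma|}\Big(\frac\varkappa\e\int|\widehat{\mathsf m\Pi_1}|\,dr\Big)^2 .
\]
Now integrate and sum over the remaining variables. By Minkowski's inequality and \eqref{pt3}, the last term contributes $O(\varkappa^2\mathsf T^2)$ and is absorbed. This proves \eqref{trace}.

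Next let $\mathsf M^2=\int\mathsf m(r)\||\sigma|^{1/2}v(r)\|^2dr$. Pairing \eqref{sv} with $\mathsf m(r)\sigma|\sigma|^{-1}v$ and using \eqref{hardy} and \eqref{pt3}, we get $\mathsf M^2\lesssim\mathsf D\mathsf E+\mathsf T\mathsf M$. In the same way, each term of the sum in \eqref{en} is $\lesssim\mathsf D\mathsf E+\mathsf T\mathsf M$. Consequently
\[
\mathsf E^2\lesssim\mathsf D\mathsf E+\mathsf T^2\lesssim\varkappa\mathsf E^2+\varkappa^{-1}\mathsf F^2 .
\]
Since $\varkappa=o(1)$, we conclude that $\|v\|\le\mathsf F$.

\emph{Step 5: regularity.} Let $\|\cdot\|_{(j)}$ be the $L^2_tH^j$ norm. Let $\mathsf t$ be either $\phi$ with $j\le3$, or the vector density $dv$ with $j\le2$. We claim that
\begin{equation}\label{transport}
\|(\mathsf t,Z\mathsf t,\p_\theta\mathsf t)\|_{(j)}\le\e^{-C}\|D_t\mathsf t\|_{(j)}+\mathsf F .
\end{equation}
By \eqref{Z} and \eqref{tail}, $Z$ costs only a factor $N\le\e^{-C}$, modulo $\mathsf F$. Also $\p_\theta\mathsf t$ is a combination of $D_t\mathsf t$, $Z\mathsf t$ and $\mathsf t$. So it suffices to estimate $\mathsf t$ itself.

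The operator $D_t$ equals $\sigma+O(\e)(1,\p_z,\p_\theta)$, plus a term which feeds $\mathsf t\cdot y$ into the tangential components. The $O(\e)$ terms are absorbed by $\N$ in the $L^2$ energy estimate, as in Step 2. We thus estimate first $\mathsf t\cdot y$ and then $\mathsf t$. Commuting $D_t$ with $\nabla^j$ produces a skew rotation term, terms $O(\e)\nabla^j\mathsf t$, and terms $O(\e^{-C})(1,\p_z,\p_\theta)\nabla^i\mathsf t$ with $i<j$. So \eqref{transport} follows by induction on $j$.

Suppose that $\|v\|_{(j)}\le\mathsf F$ for some $j\le2$. By \eqref{phi} and \eqref{transport}, the same holds for $\phi$, $\p_z\phi$ and $\p_\theta\phi$. The map $\phi\mapsto v$ and its commutators with $\p_z$ and $\Lie_{\p_\theta}$ are bounded by $\e^{-C}$ on $H^j$, so the bound also holds for $\p_zv$ and $\p_\theta v$. Apply $d$ to \eqref{v}. Since $\dv p=0$ and the vortex lines of $\omega$ lie on cylinders, $D_t\,dv$ contains no radial derivative of $p$. The term from $S$ is holomorphic in $Y$, so $\mathcal Sv$ loses no radial derivative either. Hence $\|dv\|_{(j)}\le\mathsf F$ by \eqref{transport}. Together with $\dv(Gv)=0$, elliptic regularity gives $\|v\|_{(j+1)}\le\mathsf F$.

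Starting from Step 4, we reach $\|v\|_{(3)}\le\mathsf F$, and then $\|(\phi,Z\phi)\|_{(3)}\le\mathsf F$. This bounds $\sup_t\|\Xi_\alpha\|_{H^3}$ for $|\alpha|\le N-2$. With \eqref{tail}, we get $\|\Xi\|_{\mathcal Y}\le\mathsf F$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\chi_N(\tau)$ be a cutoff as in \eqref{cut}, supported in the interior of $I$ and equal to $1$ on a fixed neighbourhood of $[0,T]$. Since $\rho\e^2L\ln N=o(1)$, Lemma \ref{holo} gives $\|\chi_NE\|_{\mathcal Y}\le e^{-c_3A}$ for some $c_3>0$. Let
\[
\mathcal Q(\Xi)=a^{-1}\big(\mathcal B[X+\Xi]-\mathcal B[X]\big)-\mathcal K\Xi .
\]
By Lemma \ref{holo}, Cauchy's estimates and the Leibniz rule, the $j$-linear term of $\mathcal Q$, $j\ge2$, has norm at most $(\e^{-C}e^{Cn_0})^j$ on $\mathcal Y$. Now $L\ll n_0=AL^{-1/20}\ll A$. By Proposition \ref{linear} and the contraction principle, the equation
\[
(\p_t+V\cdot\nabla)\Xi-\mathcal K\Xi=\mathcal Q(\Xi)-\chi_NE
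\]
has a real solution with $\|\Xi\|_{\mathcal Y}\le e^{-c_3A/2}$. In particular $\sup_t\|\Xi\|_{H^3}$ is negligible.

The map $X+\Xi$ is an embedding, being a small Lipschitz perturbation of the tubular coordinates of $\Gamma$. It satisfies \eqref{lag} wherever $\chi_N=1$. Returning to the original units, we obtain a solution of \eqref{euler} that is continuous in time with values in $H^3(\R^3)$. Its time variable satisfies
\[
Lt_{\rm ph}=\int_0^\tau a^{-1}d\tau'=\tau+O(1/L),
\]
so it is defined for $0\le t_{\rm ph}\le T/L$.

Let $\gamma_\e$ be the curve $\Gamma$ expressed in the time $Lt_{\rm ph}$. Property (1) follows from Proposition \ref{app}. By \eqref{pt1} and \eqref{pt2}, the image of $M$ lies between the tubes of radii $(1\pm C/L)\e$ about $\gamma_\e$. The vorticity at the point with label $(y,z)$ is
\[
\e^{-2}\big(2Re_3+O(L^{-1}+\mathsf m(r))\big).
\]
With \eqref{pt3}, this gives (2) and (3). Properties (1)--(3) imply \eqref{conj}.

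It remains to obtain $C^\infty$ solutions. Fix $\e$ and mollify the initial velocity. We use three standard facts \cite[Chapter 3]{MB}. Smooth solutions satisfy $\frac{d}{dt}\|\mathbf v\|_{H^j}\le C_j\|\nabla\mathbf v\|_{L^\infty}\|\mathbf v\|_{H^j}$. They can be continued as long as $\|\nabla\mathbf v\|_{L^\infty}$ stays bounded. The $L^2$ distance between two solutions grows at most at the rate $\|\nabla\mathbf v\|_{L^\infty}$ of either one.

Interpolating $C^1$ between $L^2$ and $H^3$, a continuity argument shows that the solutions with mollified data exist and are smooth on $[0,T/L]$, and that they converge to our solution in $C^1$ uniformly in time. Their flow maps converge as well, and the support of the vorticity is carried by the flow. So (1)--(3) persist, with a larger $C$, for a sufficiently fine mollification. \qed

\section{Appendix: Some basic estimates}

Convolve a fixed cutoff function with the uniform probability densities on intervals of lengths $c/(n\ln N)$, $1\le n\le N$. This changes the support by an arbitrarily small fixed amount, keeps each fixed derivative bounded, and gives a cutoff with
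\begin{equation}\label{cut}
|\chi_N^{(n)}|\le n!\,(C\ln N)^n,\qquad n\le N .
\end{equation}

\begin{lemma}\label{lift}
If $\delta_0$ is small, then for each fixed $\Lambda\ge1$ there is a linear map $F\mapsto[F]$ from bounded holomorphic functions on $\mathcal O$ to elements of $\A$ supported in $\re\lambda\ge\Lambda$, with the following properties. For each $j$ there is $j'$ such that
\[
\|(1+|\lambda|+|k|)^j[F]\|\lesssim\|F\|_{C^{j'}(\T\times I')}+L^{-j}\sup_{\mathcal O}|F| .
\]
The difference between $F$ and the value of $[F]$ is bounded in $C^j(\T\times I)$ by $e^{-A}$ times the right side. Unless stated otherwise we take $\Lambda=1$.
\end{lemma}

\begin{proof}
Take $\chi_N$ with $N=\lceil\e^{-2}\rceil$, equal to $1$ on $I$ and supported in $I'$. Let $\hat F(\lambda,k)=\iint e^{-\lambda(\tau-T_1)-iks}\chi_NF\,ds\,d\tau$. This is entire in $\lambda$. Move the contour in the inversion formula to
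\[
\re\lambda=\Lambda+\nu|k|+\min(\delta|\im\lambda|,A).
\]
Integration by parts, a complex translation in $s$, and \eqref{cut} show that $e^{-C\re\lambda}|\hat F|$ is bounded by a constant times each of
\[
(|\lambda|+|k|)^{-j'}\|F\|_{C^{j'}},\qquad e^{-\nu^{2/3}|k|/2}\sup|F|,\qquad e^{-c\min(|\lambda|/L,N)}\sup|F| .
\]
Use the first bound when $|k|+|\im\lambda|\le1/\nu$, and the geometric mean of the three otherwise. For small $\delta_0$ this absorbs $e^{C\re\lambda}$ and gives the stated bound for the measure on the contour. Its restriction to $\re\lambda\le A$ is supported in $\Sigma$, and we call it $[F]$. On the rest of the contour $|e^{\lambda(\tau-T_1)}|\le e^{-A}$.
\end{proof}

For $\kappa\gtrsim1$, convolution in $r$ with $\kappa e^{-\kappa|r|}$ is bounded, uniformly in $\kappa$ and $\e$, for the norm
\begin{equation}\label{conv}
\int|g|\,dr+\sup\mathsf d|g| .
\end{equation}
Indeed, if $\mathsf d(r')<\mathsf d(r)/2$, then $|r-r'|\ge\mathsf d(r)/2$ and the kernel is $\lesssim1/\mathsf d(r)$.

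\begin{lemma}\label{cauchy}
For $j=0,1$ and radial fields $\mathsf h$,
\begin{gather*}
\|fg\|_j\lesssim\|f\|_1\|g\|_j,\qquad\|\br m^{-1}(\nabla f\wedge\nabla g)\|_0\lesssim\|f\|_1\|g\|_1,\\
\|\br m^{-1}((e_3\times\mathsf h)\cdot\nabla f)\|_1\lesssim\|\mathsf h\|_1\|f\|_1 .
\end{gather*}
If $g$ has only indices $|m|\le A$, then $\|\D_\perp^{-1}g\|_1\lesssim\|g\|_0$. The last bound also holds with $\mathsf d$ replaced by $1$.
\end{lemma}

\begin{proof}
Near the axis, $|\cdot|_0$ is an algebra norm. Away from it, $r\nabla f\wedge\nabla g=f_rg_\theta-f_\theta g_r$, and $(e_3\times\mathsf h)\cdot\nabla$ is a radial function times $\p_\theta$. So each term has only one factor that is not bounded. The product rules follow from the Leibniz rule and
\[
(\br{n_1}+\br{n_2})e^{|n_1+n_2|}\lesssim\br{n_1+n_2}e^{|n_1|+|n_2|}.
\]

The operator $\D_\perp^{-1}$ consists of Cauchy transforms. The Cauchy transform of $g(r)e^{in\theta}$ is $2f(r)e^{i(n-1)\theta}$, where
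\[
f=\int_0^r(r'/r)^{1-n}g\,dr'\quad(n\le0),\qquad f=-\int_r^\infty(r/r')^{n-1}g\,dr'\quad(n\ge1).
\]
Its gradient consists of $g$ and $(n-1)f/r$. For $r\ge1/4$ the kernel of the latter is $\lesssim\br ne^{-c\br n|r-r'|}$, so \eqref{conv} applies. Near the axis, inserting $g=g(0)+O(r^{1/10})$ gives a constant plus $O(r^{1/10})$, uniformly in $n$. Finally, $\nabla$ commutes with $\D_\perp^{-1}$ up to the Cauchy transforms of jumps across circles. A jump is bounded by $\e^{-1}|g|_0$, and each derivative of its transform costs $\br n\lesssim\e^{-1}$. The weights $\e^{3j}$ absorb these terms.
\end{proof}

\begin{lemma}\label{bessel}
Let $(\lambda,k)\in\Sigma\setminus\{(0,0)\}$, $\lambda'=\e^2L\lambda$ and $\mathsf N=|\lambda|/\re\lambda$. The radial solution of
\[
\lambda'\dv\xi+i\e kw=F_1,\qquad\lambda'\nabla w-4i\e k\xi=F_2\quad\text{in }D,\qquad w|_{r=1}=0
\]
satisfies $\|(\xi,w)\|_1\lesssim\mathsf N^{8/5}|\lambda'|^{-1}\|(F_1,F_2)\|_0$.
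\end{lemma}

\begin{proof}
Let $\beta=2\e|k|/\lambda'$, so that $|\beta|\le1/\e$ and $\re\beta=|\beta|/\mathsf N$. With $x$ a constant multiple of the radial component of $\xi$, the system becomes
\[
r^{-1}(rx)'-\beta w=f_1,\qquad w'-\beta x=f_2 .
\]
By Lemma \ref{cauchy}, it suffices to prove $|\beta(x,w)|_0\lesssim\mathsf N^{8/5}|f|_0$. Indeed, the terms with derivatives in $\|\beta(\xi,w)\|_0$ are $O(\e^2)\|(\xi,w)\|_1$. For $|\beta|\le1$ the Green matrix is bounded, since $I_0$ has no zero in the unit disc, and the claim follows. So let $|\beta|\ge1$.

The homogeneous solutions are $(w,x)=(I_0,I_1)(\beta r)$ and $(K_0,-K_1)(\beta r)$, and their Wronskian has modulus $1/|\beta r|$. For $\re z>0$, the standard asymptotics of Bessel functions give $|I_j(z)|\lesssim e^{\re z}\br z^{-1/2}$ and $|K_j(z)|\lesssim e^{-\re z}\br z^{1/2}/|z|$. Since the zeros of $I_0$ are simple and imaginary, they also give
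\[
|I_0(\beta)|\gtrsim\min(1,\re\beta)\,e^{\re\beta}|\beta|^{-1/2}.
\]
With $\kappa=1+\re\beta$, the Green matrix $\mathsf G$ therefore satisfies
\[
|\beta\mathsf G(r,r')|\lesssim\mathsf N\kappa e^{-\kappa|r-r'|}\Big(\frac{\br{\beta r'}}{\br{\beta r}}\Big)^{1/2}\lesssim\mathsf N^{3/2}\kappa e^{-\kappa|r-r'|/2}.
\]
This bounds $\beta(x,w)$ in the norm \eqref{conv}.

For the H\"older term, subtract $-\beta^{-1}f_1(0)(1-r^2)$ from $w$, so that we may assume $f(0)=0$. The kernel bound then gives, for $r\le1/2$,
\[
|\beta(x,w)(r)|\lesssim\mathsf N^{3/2}(r+\kappa^{-1})^{1/10}|f|_0\lesssim\mathsf N^{8/5}(r+|\beta|^{-1})^{1/10}|f|_0 .
\]
This is the required bound for $r\ge1/|\beta|$. For smaller $r$, insert it into the equations and integrate from $0$.
\end{proof}

\end{document}
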